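# Vectorial Allen–Cahn systems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the sharp-interface limit of elliptic and parabolic Allen–Cahn systems with finitely many nondegenerate wells, in every dimension, assuming only an energy bound. We prove a clearing-out theorem and show that the energy concentrates on a rectifiable hypersurface carrying a uniformly elliptic tangential stress. This stress is divergence-free for critical points and drives a Brakke-type motion for the flow. Results of this kind were known only in the plane. We also show that in dimension three and higher the limit of critical points need not be a minimal surface. For the scalar equation, the same estimate proves De Giorgi's modified conjecture on the Willmore functional in all dimensions.

## 1. Introduction

### Setting

Let $n\ge2$ and $W\in C^\infty(\mathbb R^k;[0,\infty))$. We assume Bethuel's hypotheses throughout:

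- **(W1)** $\Sigma=W^{-1}(0)$ is finite and nonempty, and $D^2W>0$ on $\Sigma$.
- **(W2)** $y\cdot\nabla W(y)\ge c|y|^2$ for large $|y|$.

For statements about maps that solve no equation, we strengthen (W2) to:

- **(W3)** $D^2W(y)\ge cI$ for large $|y|$.

For $u:\Omega\subset\mathbb R^n\to\mathbb R^k$ put
$$e_\varepsilon=\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon,\qquad f_\varepsilon=\Delta u-\frac{\nabla W(u)}{\varepsilon^2},\qquad M_\varepsilon=\varepsilon(\partial_iu\cdot\partial_lu)_{i,l},$$
$$E_\varepsilon(U)=\int_Ue_\varepsilon,\qquad D_\varepsilon(U)=\int_U\varepsilon|f_\varepsilon|^2 .$$
The elliptic system is $f_\varepsilon=0$, and the parabolic system is $\partial_tu=f_\varepsilon$. The stress tensor $T_\varepsilon=e_\varepsilon I-M_\varepsilon$ satisfies
$$\operatorname{div}T_\varepsilon=-\varepsilon f_\varepsilon\cdot\nabla u. \tag{1.1}$$

For a sequence $u_j$ with $\varepsilon_j\to0$, we write $\mu,\zeta,M,\alpha$ for subsequential weak-* limits of $e_\varepsilon$, $W(u)/\varepsilon$, $M_\varepsilon$, $\varepsilon|f_\varepsilon|^2$. Constants in the statements depend only on $n$ and $W$ unless indicated.

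### Previous results

In the scalar case, critical points converge to stationary varifolds (Hutchinson–Tonegawa [12]) and flows converge to Brakke flows (Ilmanen [13]). The proofs rest on a monotonicity formula derived from versions of Modica's inequality $|\nabla u|^2\le2W(u)$ [16]. For systems this inequality fails, and so does the equipartition relation $\mu=2\zeta$ [7]. To my knowledge, the best results for systems are the following.

- Minimizers converge to minimal partitions [4, 11].
- For $n=2$, Bethuel [6] proved clearing-out and rectifiability for arbitrary critical points, and showed that $\zeta$ is a stationary varifold. He left open the higher-dimensional and parabolic problems.
- For $n=2$, Dai, Fu, Wang and Wang [8] treated the flow. They did not identify the velocity of the phase boundaries.
- For $n\ge3$, convergence of the flow is known under an energy-convergence hypothesis [14], while a regular limit flow exists [10], or for a special $\varepsilon$-dependent weakly coupled potential [15].
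- For $n\ge3$, the energy in $B_R$ of a nonconstant bounded entire solution was known to grow at least like $R^{n-2}$ [1], and faster than $R^{n-2}(\log R)^p$ for every $p$ [20].

### Results

Write $\mathcal C_r(x,t)=B_r(x)\times(t-r^2,t]$ and $\mathcal C_r=\mathcal C_r(0,0)$.

**Theorem A (clearing-out).** *There is $c>0$, and for each $\delta>0$ there is $\eta>0$, with the following property. Let $0<\varepsilon\le r$ and let $u$ be a smooth solution of $\partial_tu=f_\varepsilon$ in $\mathcal C_r$ with $\iint_{\mathcal C_r}e_\varepsilon\le\eta r^{n+1}$. Then, for some $\sigma\in\Sigma$,*
$$|u-\sigma|+\varepsilon|\nabla u|\le\delta e^{-cr/\varepsilon}\quad\text{in }\mathcal C_{r/2}.$$

Taking $\varepsilon=1$ and $r\to\infty$ gives a Liouville theorem. One-dimensional profiles show that its exponent is sharp.

**Corollary.** *Every nonconstant entire solution of $\Delta u=\nabla W(u)$ satisfies $\liminf_{R\to\infty}R^{1-n}E_1(B_R)\ge\eta>0$.*

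Call $(\mu,\zeta,M)$ an **interface** if $\mu=\theta\,\mathcal H^{n-1}\llcorner S$, where $S$ is countably $(n-1)$-rectifiable with unit normal $\nu$ and $\theta\ge\theta_0$, and if
$$M=(\nu\otimes\nu+Q)\mu,\qquad 2\zeta=(1-\operatorname{tr}Q)\mu,$$
where $Q$ is symmetric, $Q\ge0$, $Q\nu=0$ and $\operatorname{tr}Q\le1-2\kappa$. Here $\theta_0,\kappa>0$ depend only on $n$ and $W$.

With $P=I-\nu\otimes\nu$, the limiting stress is then $(P-Q)\mu$, and $2\kappa P\le P-Q\le P$. Equipartition holds exactly when $Q=0$.

**Theorem B (critical points).** *Let $u_j$ be smooth solutions of $f_{\varepsilon_j}=0$ in $\Omega$, with $\varepsilon_j\to0$ and $E_{\varepsilon_j}(\Omega)\le E_0$. Along a subsequence:*

1. *$S=\operatorname{spt}\mu$ is countably $(n-1)$-rectifiable, and $\mathcal H^{n-1}(S)\le CE_0$. Moreover $\mu(B_r(x))\ge\eta r^{n-1}$ whenever $x\in S$ and $B_r(x)\subset\Omega$.*
2. *On each component of $\Omega\setminus S$, $u_j$ converges locally uniformly to a well.*
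3. *$(\mu,\zeta,M)$ is an interface, and $\operatorname{div}\big((P-Q)\mu\big)=0$.*

For $n=2$ we have $(P-Q)\mu=2P\zeta$, so item 3 is Bethuel's stationarity theorem. For $n\ge3$ the tensor $Q$ cannot be removed.

**Theorem C (non-minimal limits).** *Let $n\ge3$ and $W(y)=\frac12(1-|y|^2)^2+\frac18(y_2^2+y_3^2)$ on $\mathbb R^3$. There is a sequence as in Theorem B for which $S$ is a nonempty smooth hypersurface with nowhere vanishing mean curvature. In particular, no nonzero weight makes $S$ a stationary varifold.*

**Theorem D (the flow).** *Let $u_j$ be smooth solutions of $\partial_tu=f_{\varepsilon_j}$ in $\Omega\times(0,t_*)$, with $\varepsilon_j\to0$ and $e_{\varepsilon_j}$ bounded in $L^1_{\rm loc}$. Along a subsequence:*

1. *$e_{\varepsilon_j}(\cdot,t)\,dx\rightharpoonup\mu_t$ for every $t$, and $\mu=\mu_t\,dt$. Every time slice of $\operatorname{spt}\mu$ has locally finite $\mathcal H^{n-1}$ measure. On each component of the complement of $\operatorname{spt}\mu$, $u_j$ converges locally uniformly to a well.*
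2. *$\zeta=\zeta_t\,dt$ and $M=M_t\,dt$. For a.e. $t$, $(\mu_t,\zeta_t,M_t)$ is an interface and $\operatorname{div}((P-Q)\mu_t)=h\mu_t$, where $h\in L^2_{\rm loc}(\mu)$.*
3. *For all $0<t_1<t_2<t_*$ and $0\le\phi\in C^1_c(\Omega\times(0,t_*))$,*
$$\int\phi\,d\mu_{t_2}-\int\phi\,d\mu_{t_1}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+\nabla\phi\cdot h-\phi|h|^2\big)\,d\mu_t\,dt.$$
4. *The phases move with velocity $h$. That is, the indicator $\chi_\sigma$ of the set where $u_j\to\sigma$ is in $BV_{\rm loc}$ in space-time, $|D\chi_\sigma|\ll\mu$, and $(h,1)\cdot D\chi_\sigma=0$.*

*If $\mu=2\zeta$, then $h$ is the mean curvature vector of $\mu_t$, and $(\mu_t)$ is a rectifiable Brakke flow.*

The stationary solutions of Theorem C show that the last conclusion fails without an additional hypothesis.

Theorems A, B and D all follow from one inequality for arbitrary maps.

**Theorem E.** *Assume (W3).*

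*(i) Let $0<\varepsilon\le r$, $0<\eta\le\frac14$ and $u\in C^2(B_r)$, with $E_\varepsilon(B_r)\le\eta r^{n-1}$. Then*
$$E_\varepsilon(B_{r/2})\le C\Big(\frac1{|\log\eta|}+\frac{\varepsilon^2}{r^2}\Big)\big(E_\varepsilon(B_r)+r^2D_\varepsilon(B_r)\big). \tag{1.2}$$

*(ii) Let $u_j\in C^2(\Omega)$ and $\varepsilon_j\to0$, with $E_{\varepsilon_j}+D_{\varepsilon_j}$ locally bounded. Then $(\mu,\zeta,M)$ is an interface, $\operatorname{div}((P-Q)\mu)=h\mu$, and $|h|^2\mu\le\alpha$.*

The last result was proved for $n=2,3$ by Röger and Schätzle [17]. To my knowledge it was open for $n\ge4$.

**Theorem F (De Giorgi's modified conjecture).** *Let $k=1$, $W=\frac14(1-u^2)^2$ and $c_W=\int_{-1}^1\sqrt{2W}$. Let $u_j\in W^{2,2}_{\rm loc}(\Omega)$ and $\varepsilon_j\to0$, with $E_{\varepsilon_j}+D_{\varepsilon_j}$ bounded. Then $\mu/c_W$ is an integral varifold whose mean curvature satisfies $|H|^2\mu\le\alpha$. Consequently, for every open $U\Subset\Omega$ with $C^2$ boundary,*
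$$\Gamma(L^1)\text{-}\lim_{\varepsilon\to0}\,(E_\varepsilon+D_\varepsilon)(2\cdot\mathbf 1_U-1)=c_W\int_{\partial U}(1+|H|^2)\,d\mathcal H^{n-1}.$$

For $n\ge3$, I do not prove an upper bound on $\theta$, or regularity of $S$ beyond rectifiability. I also do not derive a closed evolution equation for $Q$.

### Method

After averaging at scale $\varepsilon$, the stress per unit energy lies in a convex set of matrices with at most one small or negative eigenvalue. We run the heat flow on the stress and the energy. Identity (1.1) then forces the entropy of the energy to decrease no faster than that of a hyperplane, up to an integrable error. This replaces the monotonicity formula.

Entropy along the heat flow was recently used for PDE-constrained measures and the anisotropic Michael–Simon inequality by De Philippis, Gennaioli, Pigati and Rindler [9]. Proposition 2.1 belongs to that circle of ideas. I claim no priority for the mechanism, and I prove the version needed here in full.

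## 2. An entropy inequality

For $0<\kappa\le1$, consider the convex set
$$\mathcal K_\kappa=\{I-B:\ B=B^T\ge0,\ \operatorname{tr}B\le2-2\kappa\}.$$
The eigenvalues $\lambda_1\le\dots\le\lambda_n$ of any $A\in\mathcal K_\kappa$ lie in $[-1,1]$. The second largest eigenvalue of $B$ is at most $\frac12\operatorname{tr}B$, so $\lambda_2\ge\kappa$.

**Proposition 2.1.** *Let $\rho_0>0$ be a smooth function and $\mathbf T_0$ a smooth matrix field on $\mathbb R^n$, with $\mathbf T_0/\rho_0\in\mathcal K_\kappa$ and $|\nabla\rho_0|\le\rho_0$. Assume that $\rho_0$ is comparable to $e^{-\gamma|x|}$ for some $\gamma>0$, and that each derivative of $\rho_0$ and $\mathbf T_0$ is bounded by a multiple of $\rho_0$. Put*
$$m=\int\rho_0,\qquad J=\int\frac{|\operatorname{div}\mathbf T_0|^2}{\rho_0}.$$
*Then for all $R\ge1$,*
$$\int\rho_0\log\rho_0\le m\log\frac m{R^{n-1}}+C(n,\kappa)\,(m+R^2J).$$

*Proof.* Let $\rho=e^{s\Delta}\rho_0$, $\mathbf T=e^{s\Delta}\mathbf T_0$, $A=\mathbf T/\rho$ and $L=\log\rho$. The heat kernel is positive and $\mathcal K_\kappa$ is convex, so the hypotheses persist, locally uniformly in $s$. In particular $A$ and $\nabla L$ are bounded with all their derivatives, which justifies the integrations by parts below.

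*Step 1: the error term.* Direct computation gives $(\partial_s-\Delta)(\rho|A|^2)=-2\rho|\nabla A|^2$. Hence
$$\int_0^\infty\!\!\int\rho|\nabla A|^2\le nm/2.$$
Cauchy–Schwarz under the heat kernel gives $\int|\operatorname{div}\mathbf T|^2/\rho\le J$ for each $s$. Also $A\nabla L=\rho^{-1}\operatorname{div}\mathbf T-\operatorname{div}A$. Thus $\mathcal E=|\nabla A|^2+|A\nabla L|^2$ satisfies
$$\int_0^{R^2}\!\!\int\rho\,\mathcal E\le C(m+R^2J). \tag{2.1}$$

*Step 2: the uncontrolled direction.* Take a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\kappa/3]$ and to $0$ on $[2\kappa/3,\infty)$. Let $v$ be $\chi(\lambda_1(A))$ times a unit eigenvector for $\lambda_1(A)$. On the support of $\chi$ we have $\lambda_2-\lambda_1\ge\kappa/3$. So, locally and up to sign, $v$ is smooth, and $|\nabla v|\le C|\nabla A|$. We claim that
$$|\nabla L|^2\le(v\cdot\nabla L)^2+C\mathcal E,\qquad |((v\cdot\nabla)v)\cdot\nabla L|\le C\mathcal E. \tag{2.2}$$

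Where $\lambda_1>\kappa/3$, we have $|\nabla L|\le3\kappa^{-1}|A\nabla L|$, and both bounds follow. Where $\lambda_1\le\kappa/3$, the length $|v|=1$ is maximal, so each $\partial_iv$ is orthogonal to $v$. The component of $\nabla L$ orthogonal to $v$ has length at most $\kappa^{-1}|A\nabla L|$. This proves (2.2).

*Step 3: a divergence identity.* The field
$$X=(v\cdot\nabla L)\,v+(v\cdot\nabla)v-(\operatorname{div}v)\,v$$
is even in $v$, so it is globally defined and smooth. When we expand $\operatorname{div}X+X\cdot\nabla L$, the second derivatives of $v$ cancel, and so do the terms $(\operatorname{div}v)(v\cdot\nabla L)$. What remains is
$$\frac{\operatorname{div}(\rho X)}\rho=(v\cdot\nabla L)^2+D^2L(v,v)+2((v\cdot\nabla)v)\cdot\nabla L+\sum_{i,l}\partial_iv_l\,\partial_lv_i-(\operatorname{div}v)^2 .$$

The function $e^{|x|^2/4s}\rho$ is a positive superposition of exponentials, hence log-convex. So $D^2L\ge-I/(2s)$. Integrate the identity against $\rho$, and use $|v|\le1$ and (2.2):
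$$\int\rho|\nabla L|^2\le\frac m{2s}+C\int\rho\,\mathcal E. \tag{2.3}$$

*Step 4: integration in $s$.* The entropy $\mathrm{Ent}(s)=\int\rho\log\rho$ satisfies $-\mathrm{Ent}'=\int\rho|\nabla L|^2$. On $[0,1]$ we bound this by $m$, using $|\nabla L|\le1$. On $[1,R^2]$ we use (2.3) and (2.1). This gives
$$\mathrm{Ent}(0)\le\mathrm{Ent}(R^2)+m\log R+C(m+R^2J).$$
Finally $\rho\le mR^{-n}$ at $s=R^2$, so $\mathrm{Ent}(R^2)\le m\log(mR^{-n})$. ∎

## 3. Proof of Theorem E(i)

In this section we assume (W3), scale to $\varepsilon=1$, and drop the subscript.

**Lemma 3.1.** *There is a compact set $K\subset\mathbb R^k\setminus\Sigma$ with the following property. For $u\in C^2(\Omega)$ and $\psi\in C_c^\infty(\Omega)$, put*
$$N_1=\int\psi^2e,\qquad N_2=\int(\psi^2|f|^2+|\nabla\psi|^2e).$$
*Then*
$$\int\psi^2|D^2u|^2\le C(N_1+N_2), \tag{3.1}$$
$$N_1\le C\int\psi^2\mathbf 1_K(u)+CN_2. \tag{3.2}$$

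*Proof.* Repeated indices are summed. Expanding the square and integrating by parts,
$$\int\psi^2|f|^2=\int\psi^2\big(|\Delta u|^2+|\nabla W(u)|^2+2D^2W(\partial_iu,\partial_iu)\big)+4\int\psi\,\partial_i\psi\,\nabla W(u)\cdot\partial_iu .$$
Since $D^2W\ge-CI$, Young's inequality gives $\int\psi^2|\Delta u|^2\le C(N_1+N_2)$. The standard inequality $\int\psi^2|D^2u|^2\le C\int(\psi^2|\Delta u|^2+|\nabla\psi|^2|\nabla u|^2)$ then yields (3.1).

Choose a smooth $Y:\mathbb R^k\to\mathbb R^k$ with $Y(y)=y-\sigma$ near each $\sigma\in\Sigma$ and $Y(y)=y$ for large $|y|$. Convexity along rays shows that $y\cdot\nabla W\ge W/2\ge c|y|^2$ for large $|y|$. Hence $|Y|^2\le CW$ everywhere. Outside some compact $K\subset\mathbb R^k\setminus\Sigma$, we also have $DY=I$ and $Y\cdot\nabla W\ge cW$. Therefore
$$\partial_i\big(Y(u)\cdot\partial_iu\big)\ge ce-C\,\mathbf 1_K(u)(1+|\nabla u|^2)-C\sqrt e\,|f|.$$
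Testing with $\psi^2$ gives
$$N_1\le C\int\psi^2\mathbf 1_K(u)(1+|\nabla u|^2)+C\sqrt{N_1N_2}. \tag{3.3}$$

Let $\beta(y)=y/\sqrt{1+|y|^2}$. It is bounded, and $D\beta$ is positive definite, uniformly on $K$. The divergence of the Lipschitz field $\psi^2|\nabla u|\,\beta(u)\cdot\nabla u$ has integral zero. Together with (3.1), this gives
$$\int\psi^2\mathbf 1_K(u)|\nabla u|^3\le C\int\big(\psi^2|\nabla u||D^2u|+|\psi||\nabla\psi||\nabla u|^2\big)\le C(N_1+N_2).$$
Insert $|\nabla u|^2\le\delta|\nabla u|^3+\delta^{-2}$ in (3.3), with $\delta$ small, and absorb $N_1$. This proves (3.2). ∎

We now prove (1.2) on a ball $B_R$. Put $N=E(B_R)+R^2D(B_R)$. We may assume $N<\infty$ and $R\ge8\sqrt n$, since otherwise (1.2) is trivial.

Take $\phi\in C_c^\infty(B_{3R/4};[0,1])$ with $\phi=1$ on $B_{R/2}$ and $|\nabla\phi|\le C/R$. Set
$$g=\phi^2|f|^2+|\nabla\phi|^2e,\qquad b=\phi^2\mathbf 1_K(u),\qquad m=\int(\phi^2e+g).$$
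Then $\int g\le CN/R^2$. If $\int\phi^2e\le\int g$, we are done. Otherwise $0<m\le2E(B_R)$, and so
$$\Lambda:=\log\frac{R^{n-1}}m\ge\log\frac1{2\eta}\ge\frac12|\log\eta|.$$

*Step 1: the averaged stress.* Let $G=c_\gamma\exp(-\gamma\sqrt{1+|x|^2})$, with $\int G=1$. Then $|\nabla G|\le\gamma G$, and every derivative of $G$ is bounded by a multiple of $G$. Define
$$\rho_0=G*(\phi^2e+g),\qquad\mathbf T_0=G*(\phi^2T+gI).$$

Apply (3.2) with $\psi=\phi\sqrt{G(x-\cdot)}$, for which $|\nabla\psi|^2\le G(x-\cdot)(\gamma^2\phi^2+2|\nabla\phi|^2)$. Fix $\gamma=\gamma(n,W)\le1$ small enough to absorb the term containing $\gamma^2$. We obtain the pointwise bound
$$\rho_0\le C\,G*(b+g)\le C'\,G*(\phi^2W(u)+g). \tag{3.4}$$
The matrix $\rho_0I-\mathbf T_0=G*(\phi^2M_1)$ is nonnegative and has trace $2\rho_0-2G*(\phi^2W(u)+g)$. By (3.4), $\mathbf T_0/\rho_0\in\mathcal K_\kappa$ for some $\kappa=\kappa(n,W)$.

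By (1.1), $|\operatorname{div}(\phi^2T)|\le C\sqrt{\phi^2e}\sqrt g$. Also $|\nabla G*g|\le G*g\le\rho_0$. Cauchy–Schwarz gives $|\operatorname{div}\mathbf T_0|^2\le C\rho_0\,G*g$, so $J\le CN/R^2$. Proposition 2.1 now yields
$$m\Lambda\le\int\rho_0\,\ell+CN,\qquad\text{where }\ell=\max(-\log\rho_0,0). \tag{3.5}$$

*Step 2: regions of low density.* The function $\ell$ is 1-Lipschitz, so $G*\ell\le\ell+C$. By (3.4),
$$\int\rho_0\,\ell\le C\int(b+g)(1+\ell). \tag{3.6}$$
On $B_R$ we have $\rho_0\ge ce^{-2R}m$, hence $\ell\le CR+\Lambda$. Therefore
$$\int g(1+\ell)\le CN(1+\Lambda/R^2). \tag{3.7}$$

To treat $b$, tile $\mathbb R^n$ by unit cubes $q$, and keep those with $b_q:=\int_qb>0$. They lie in $B_R$, and $b_q\le1$. On $q$ we have $\rho_0\ge c\int_q\phi^2e\ge c'b_q$. Thus
$$\int_qb(1+\ell)\le Cb_q(1+|\log b_q|)\le Cb_q^{\frac{n-1}n}\le C\,|q\cap\{u\in K\}|^{\frac{n-1}n}.$$
Choose $\omega\in C_c^\infty(\mathbb R^k\setminus\Sigma)$ equal to $1$ on $K$. Then $|\omega(u)|+|\nabla(\omega(u))|\le Ce$. The embedding $W^{1,1}(q)\subset L^{n/(n-1)}(q)$ bounds the last expression by $C\int_qe$. Summing over the cubes,
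$$\int b(1+\ell)\le CN. \tag{3.8}$$

Combining (3.5)–(3.8) gives $m\le CN(\Lambda^{-1}+R^{-2})$. Since $E(B_{R/2})\le m$, this proves (1.2). ∎

## 4. Proof of Theorem A

Solutions of the flow satisfy
$$\partial_te_\varepsilon=\operatorname{div}(\varepsilon\,\partial_tu\cdot\nabla u)-\varepsilon|\partial_tu|^2. \tag{4.1}$$
Hence, for a cutoff $\chi$ compactly supported in space,
$$\frac d{dt}\int\chi^2e_\varepsilon+\frac12\int\chi^2\varepsilon|\partial_tu|^2\le C\int(|\nabla\chi|^2+|\chi\,\partial_t\chi|)\,e_\varepsilon. \tag{4.2}$$

By (W2), there is $L_0$ such that $(|u|^2-L_0^2)_+$ is subcaloric and at most $CW(u)$. The mean value inequality gives
$$\sup_{\mathcal C_{7r/8}}|u|^2\le L_0^2+C\varepsilon r^{-n-2}\iint_{\mathcal C_r}e_\varepsilon. \tag{4.3}$$
For $\eta\le1$, this bounds $u$ on $\mathcal C_{7r/8}$ in terms of $n$ and $W$. We may therefore interpolate between $W$ and $|y|^2$ outside a large fixed ball, and assume (W3).

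Scale to $\varepsilon=1$ and $r=R\ge1$. Fix $z=(x,t)\in\mathcal C_{3R/4}$. For $s\le R/8$ put
$$\Theta(s)=s^{-n-1}\iint_{\mathcal C_s(z)}e.$$
By (4.2),
$$\sup_{t-s^2/4<t'\le t}\int_{B_{s/2}(x)}e(\cdot,t')+\iint_{\mathcal C_{s/2}(z)}|\partial_tu|^2\le Cs^{n-1}\Theta(s).$$

Suppose $s\ge2$ and $\Theta(s)\le\eta_0$, with $\eta_0$ small. Apply (1.2) on $B_{s/2}(x)$ at each time, with $f=\partial_tu$, and integrate in time. This gives
$$\Theta(s/4)\le C\big(|\log(C\eta_0)|^{-1}+s^{-2}\big)\,\Theta(s).$$
Fix $\eta_0$ and $s_0\ge2$ so that the factor is at most $1$ for $s\ge s_0$.

We have $\Theta(R/8)\le8^{n+1}\eta$. If this is at most $\eta_0$, iteration produces $s\in[1/8,s_0]$ with $\Theta(s)\le8^{n+1}\eta$. Thus $\iint_{\mathcal C_{1/8}(z)}W(u)\le C\eta$.

Interior parabolic estimates give $|\nabla u|+|\partial_tu|\le C$ on $\mathcal C_{1/16}(z)$. So $W(u(z))\to0$ as $\eta\to0$, uniformly in $z$, $R$ and $u$. Given a small $\delta'>0$, we can therefore choose $\eta$ so that $|u-\sigma|\le\delta'$ on $\mathcal C_{3R/4}$. By connectedness, $\sigma$ is a single well.

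By (W1), $w=|u-\sigma|^2$ satisfies $\partial_tw-\Delta w+a^2w\le0$ there, for some $a=a(W)>0$. For $(x_0,t_0)\in\mathcal C_{5R/8}$, compare $w$ on $\mathcal C_{R/8}(x_0,t_0)$ with
$$\delta'^2\Big(\frac{\sum_i\cosh(a(x-x_0)_i)}{\cosh(aR/(8\sqrt n))}+e^{-a^2(t-t_0+R^2/64)}\Big).$$
This gives $|u-\sigma|\le C\delta'e^{-cR}$ on $\mathcal C_{5R/8}$. Interior estimates give the same bound for $|\nabla u|$ on $\mathcal C_{R/2}$. Choose $\delta'$ small in terms of $\delta$. ∎

## 5. Proof of Theorem E(ii)

We need two facts about measures. In the plane, the structure theory of divergence-constrained measures was applied to this problem in [8].

**Lemma 5.1.** *Let $\mu$ be a Radon measure and $A$ a bounded matrix field with $\operatorname{rank}A\ge n-1$ $\mu$-a.e. Suppose that $\operatorname{div}(A\mu)=h\mu$ with $h\in L^1_{\rm loc}(\mu)$, and that $\mu$ has positive upper $(n-1)$-density $\mu$-a.e. Then $\mu$ is $(n-1)$-rectifiable.*

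*Proof.* This is due to Arroyo-Rabasa, De Philippis, Hirsch and Rindler. Let $\mathcal I^{n-1}$ denote the integral-geometric measure. Their Theorem 1.3 in [3] concerns measures annihilated by a constant-coefficient operator. It says that, almost everywhere on an $\mathcal I^{n-1}$-null set, every hyperplane contains a nonzero frequency at which the principal symbol annihilates the polar.

Apply it to the measure $(A\mu,h\mu)$ and the operator $(T,F)\mapsto\operatorname{div}T-F$. The conclusion is that $\ker A$ meets every hyperplane nontrivially, that is, $\dim\ker A\ge2$. This is excluded, so $\mu\ll\mathcal I^{n-1}\ll\mathcal H^{n-1}$.

By the density hypothesis, $\mu$ is concentrated on a set of $\sigma$-finite $\mathcal H^{n-1}$ measure. The purely unrectifiable part of this set is $\mathcal I^{n-1}$-null by the Besicovitch–Federer theorem. ∎

**Lemma 5.2.** *Let $X$ be a vector-valued Radon measure on an open subset of $\mathbb R^d$ whose divergence is a Radon measure. Let $\Gamma$ be countably $(d-1)$-rectifiable with locally finite measure. Write the Lebesgue decomposition as $X=a\,\mathcal H^{d-1}\llcorner\Gamma+X^s$. Then $a$ is tangent to $\Gamma$ a.e.*

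*Proof.* Almost every $x\in\Gamma$ has an approximate tangent plane, is a Lebesgue point of $a$, and satisfies
$$|X^s|(B_r(x))=o(r^{d-1}),\qquad|\operatorname{div}X|(B_r(x))=O(r^{d-1}).$$
The blow-ups of $X$ at $x$, normalized by $r^{1-d}$, converge to $a(x)\mathcal H^{d-1}\llcorner T_x\Gamma$. Their divergences have local mass $O(r)$. So the limit is divergence-free, which forces $a(x)\in T_x\Gamma$. ∎

We now prove Theorem E(ii).

*Step 1: the limiting stress.* Rescaling (3.2) gives
$$\int\psi^2e_\varepsilon\le C\int\psi^2\frac{W(u)}\varepsilon+C\varepsilon^2\int\big(\psi^2\varepsilon|f_\varepsilon|^2+|\nabla\psi|^2e_\varepsilon\big).$$
Hence $\zeta\ge\kappa\mu$ for some $\kappa=\kappa(n,W)>0$. Since $\mu=\frac12\operatorname{tr}M+\zeta$, we have $M=B\mu$ with $I-B\in\mathcal K_\kappa$.

By (1.1) and Cauchy–Schwarz, $-\varepsilon f_\varepsilon\cdot\nabla u$ converges as a measure to $\operatorname{div}((I-B)\mu)=h\mu$, with $h\in L^2_{\rm loc}(\mu)$. Passing to the limit in Young's inequality gives, for $0\le\phi\in C_c$ and continuous $X$,
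$$2\int\phi\,X\cdot h\,d\mu\le\int\phi\,d\alpha+\int\phi\,BX\cdot X\,d\mu. \tag{5.1}$$
By density, (5.1) holds for all $X\in L^2_{\rm loc}(\mu)$.

*Step 2: the lower density bound.* Fix $\eta\le\frac14$ with $C/|\log\eta|\le2^{-n-2}$, where $C$ is the constant in (1.2). Pass to the limit in (1.2) on radii $r'<r$, and let $r'\uparrow r$. For balls $B_r\Subset\Omega$ we obtain
$$\mu(B_r)<\eta r^{n-1}\quad\Longrightarrow\quad\mu(B_{r/2})\le2^{-n-2}\big(\mu(B_r)+r^2\alpha(B_r)\big). \tag{5.2}$$

By Besicovitch's differentiation theorem, at $\mu$-a.e. $x$ both $\alpha(B_r(x))/\mu(B_r(x))$ and $r^n/\mu(B_r(x))$ stay bounded as $r\to0$. At such a point, $r^2\alpha(B_r)\le\mu(B_r)$ for all $r\le r_x$.

Suppose that $\mu(B_r)<\eta r^{n-1}$ for one $r\le r_x$. Then (5.2) can be iterated, and gives $\mu(B_{2^{-i}r})\le2^{-i(n+1)}\mu(B_r)$ for all $i$. This contradicts the boundedness of the second ratio. Therefore
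$$\liminf_{r\to0}r^{1-n}\mu(B_r(x))\ge\eta\quad\text{for }\mu\text{-a.e. }x.$$
By Lemma 5.1, $\mu=\theta\mathcal H^{n-1}\llcorner S$ is rectifiable, and $\theta\ge\theta_0:=\eta/|B_1^{n-1}|$.

*Step 3: the tensor $Q$.* Lemma 5.2, applied to the rows of $(I-B)\mu$, gives $B\nu=\nu$. Thus $B=\nu\otimes\nu+Q$ with $Q=PBP\ge0$. It follows that $2\zeta=(1-\operatorname{tr}Q)\mu$ and $\operatorname{tr}Q\le1-2\kappa$. In particular $B\le I$, so (5.1) with $X=h$ gives $|h|^2\mu\le\alpha$. ∎

## 6. Proofs of Theorems D and B

**Proof of Theorem D.** By (4.3), $|u_j|\le L_0+1$ on any given compact set for large $j$. All the assertions are local, so we may modify $W$ as in Section 4 and assume (W3).

*Item 1.* By (4.2), the energy is locally bounded at each time, locally uniformly in time. The dissipation $\varepsilon_j|\partial_tu_j|^2=\varepsilon_j|f_{\varepsilon_j}|^2$ is bounded in $L^1_{\rm loc}$.

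For $\chi\in C_c^\infty(\Omega)$, the derivative of $t\mapsto\int\chi^2e_{\varepsilon_j}$ is bounded above on compact time intervals, uniformly in $j$. As in [13], Helly's theorem and a diagonal argument give convergence to $\mu_t$ for every $t$. Dominated convergence gives $\mu=\mu_t\,dt$.

Fix a small $\delta$ in Theorem A, and the corresponding $\eta$. Near any point outside $\operatorname{spt}\mu$, Theorem A shows that $u_j$ is exponentially close to a well for large $j$. The complement of $\operatorname{spt}\mu$ has countably many components. Along a further subsequence, the well is fixed on each component.

If $(x,t)\in\operatorname{spt}\mu$, then
$$\mu\big(\overline{\mathcal C_r(x,t+r^2/8)}\big)\ge\eta r^{n+1} \tag{6.1}$$
whenever this closed cylinder lies in the domain. Otherwise Theorem A would give $\mu=0$ near $(x,t)$.

By (6.1) and the local bound on the measures $\mu_s$, at most $O(r^{1-n})$ disjoint closed balls of radius $r$ can be centred on a given compact part of a time slice of $\operatorname{spt}\mu$. So that slice has locally finite $\mathcal H^{n-1}$ measure.

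*Item 2.* By Fatou's lemma, for a.e. $t$ and each $U\Subset\Omega$, the quantity $D_{\varepsilon_j}(U)$ at time $t$ is bounded along some subsequence. By Theorem E(ii), $\mu_t$ is rectifiable with density at least $\theta_0$.

Step 1 of Section 5, integrated in time, applies to the space-time limits. It gives $\kappa\mu\le\zeta\le\mu$, $M=B\mu$, $\operatorname{div}_x((I-B)\mu)=h\mu$, and (5.1). Testing with a countable dense family of functions shows that $\operatorname{div}((I-B)\mu_t)=h\mu_t$ for a.e. $t$. Step 3 of Section 5 then proves item 2, and also $|h|^2\mu\le\alpha$.

*Item 3.* Multiply (4.1) by $\phi$ and integrate over $\Omega\times(t_1,t_2)$. The flux $-\varepsilon_j\partial_tu_j\cdot\nabla u_j$ converges to $h\mu$. Its local mass over a time interval of length $s$ is $O(\sqrt s)$, uniformly in $j$, so it does not concentrate at $t_1$ or $t_2$. For the dissipation, use lower semicontinuity and $\alpha\ge|h|^2\mu$.

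*Item 4.* Let $F\in C_c^\infty(\mathbb R^k)$ equal $1$ near $\sigma$ and $0$ near the other wells. By item 1, $F(u_j)\to\chi_\sigma$ in $L^1_{\rm loc}$. Since $|\nabla F|\le C\sqrt W$, for every $\lambda\ge1$ we have
$$|\nabla_{x,t}(F(u_j))|\le C\big(\lambda e_{\varepsilon_j}+\lambda^{-1}\varepsilon_j|\partial_tu_j|^2\big).$$
Hence $|D\chi_\sigma|\le C(\lambda\mu+\lambda^{-1}\alpha)$. Letting $\lambda\to\infty$ on $\mu$-null sets gives $|D\chi_\sigma|\ll\mu$.

Let $\Gamma$ be the space-time reduced boundary of the phase, so that $|D\chi_\sigma|=\mathcal H^n\llcorner\Gamma$. By the absolute continuity just proved, the density of $\mu$ with respect to this measure is positive a.e. on $\Gamma$. By (4.1), the measure $(h,1)\mu$ has space-time divergence $-\alpha$. Lemma 5.2 shows that $(h,1)$ is tangent to $\Gamma$, which is item 4.

Finally, if $\mu=2\zeta$, then $Q=0$ and $\operatorname{div}(P\mu_t)=h\mu_t$. So $h$ is the mean curvature vector. Taking $X=\lambda Ph$ in (5.1) and letting $\lambda\to\infty$ shows that $h$ is normal. Item 3 is then Brakke's inequality. ∎

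**Proof of Theorem B.** Regard $u_j$ as a time-independent flow. Then $\alpha=0$, so $h=0$, and Theorem D gives items 2 and 3. Inequality (6.1) gives the density bound at every point of $S$. The standard comparison theorem for densities then gives $\mathcal H^{n-1}\llcorner S\le C\mu$. So $\mathcal H^{n-1}(S)\le CE_0$, and $S$ is rectifiable because $\mu$ is. ∎

## 7. Proof of Theorem C

We build a wall whose internal phase winds rapidly around an axis. The mechanism is that of current-carrying defects in field theory [21]. It suffices to treat $n=3$, since higher dimensions follow by adding dummy variables.

Let $\varepsilon=1/j$. In cylindrical coordinates $(r,\vartheta,z)$, with $2<r<3$, consider
$$u=(a,\ b\cos j\vartheta,\ b\sin j\vartheta),\qquad v=(a,b)=v(r,z).$$
Then $e_\varepsilon=\frac\varepsilon2|\nabla v|^2+\frac1\varepsilon w_{s(r)}(v)$, where
$$w_s(v)=\tfrac12(1-|v|^2)^2+\tfrac12s^2b^2,\qquad s(r)=\sqrt{\tfrac14+r^{-2}}\in(0.6,\,0.8).$$
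The Euler–Lagrange system of $F_\varepsilon(v)=\iint re_\varepsilon\,dr\,dz$ is exactly $f_\varepsilon=0$ for $u$.

*The profile and its calibration.* The potential $w_s$ is that of the Montonen–Sarker–Trullinger–Bishop model [18]. Its kink and superpotential are classical. The curve
$$q_s(t)=\big(\tanh st,\ \sqrt{1-s^2}\,\operatorname{sech}st\big)$$
satisfies $|q_s'|^2=2w_s(q_s)$ and $\int|q_s'|^2=2s-\frac23s^3$.

Put $d=\sqrt{(a+s)^2+b^2}$ and $\Phi_s(v)=d\,(1+sa-d^2/3)$. This function is locally Lipschitz. Where $d\ne0$, we have $\nabla\Phi_s=(1+sa-d^2)\nabla d+(sd,0)$, and so
$$|\nabla\Phi_s|^2=(1+2sa+s^2-d^2)^2+s^2b^2=2w_s.$$
Moreover $\Phi_s(1,0)-\Phi_s(-1,0)=2s-\frac23s^3$.

Let $\lambda(r)=2s(r)-\frac23s(r)^3$. Then $\lambda>1$ and $\lambda'<0$. Define
$$\Psi(r,v)=\frac{\Phi_{s(r)}(v)-\Phi_{s(r)}(-1,0)}{\lambda(r)}.$$
This function is smooth near the two wells, and takes the values $0$ and $1$ at them for every $r$. Hence $|\partial_r\Psi|\le C\sqrt{w_{s(r)}(v)}$ for $|v|\le1$.

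*The surface.* Define $\beta(r)\in(0,\pi/2)$ by $\sin\beta=1/(r\lambda)$, and let $g'=\tan\beta$. Set
$$O=\{2<r<3,\ |z-g(r)|<1\},\qquad\Gamma=\{z=g(r)\}\cap O,$$
$$\tau=(\cos\beta,\sin\beta),\qquad\nu=(-\sin\beta,\cos\beta).$$
The field $Z=r\lambda\nu=(-1,r\lambda\cos\beta)$ is divergence-free in the $(r,z)$-plane.

Let $\Omega$ and $S$ be obtained by rotating $O$ and $\Gamma$ about the axis. The scalar mean curvature of $S$ is
$$r^{-1}(r\sin\beta)'=r^{-1}(1/\lambda)'>0.$$

*The solutions.* Put $v^0_\varepsilon=q_{s(r)}\big((z-g(r))\cos\beta(r)/\varepsilon\big)$. The function $(z-g)\cos\beta$ has unit gradient on $\Gamma$, and the profile converges exponentially at infinity. Therefore
$$F_\varepsilon(v_\varepsilon^0)\to F_0:=\int_\Gamma r\lambda\,d\mathcal H^1.$$

Let $v_\varepsilon$ minimize $F_\varepsilon$ on $O$ with the boundary values of $v^0_\varepsilon$. Projection onto the unit disk does not increase $F_\varepsilon$, so we may take $|v_\varepsilon|\le1$. The minimizer is smooth in $O$ and continuous on $\overline O$. It defines a solution $u_j$ on $\Omega$ with bounded energy.

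*The limit.* Let $\psi_\varepsilon=\Psi(r,v_\varepsilon)$ and $w=w_{s(r)}(v_\varepsilon)$. Note that $\int_O\sqrt w=O(\sqrt\varepsilon)$. Almost everywhere, for each unit vector $\xi$,
$$\lambda|\partial_\xi\psi_\varepsilon|\le\sqrt{2w}\,|\partial_\xi v_\varepsilon|+C\sqrt w. \tag{7.1}$$
Taking $\xi=\nu$ gives
$$re_\varepsilon-Z\cdot\nabla\psi_\varepsilon\ge\tfrac12r\varepsilon|\partial_\tau v_\varepsilon|^2-C\sqrt w. \tag{7.2}$$

On $\partial O$, $\psi_\varepsilon\to\mathbf 1_{\{z>g\}}$ boundedly and a.e. By the divergence theorem,
$$\int_OZ\cdot\nabla\psi_\varepsilon\to\int_\Gamma Z\cdot\nu\,d\mathcal H^1=F_0.$$
Since $\limsup F_\varepsilon(v_\varepsilon)\le F_0$, inequality (7.2) implies
$$re_\varepsilon-Z\cdot\nabla\psi_\varepsilon\to0\ \text{ in }L^1(O),\qquad\int_O\varepsilon|\partial_\tau v_\varepsilon|^2\to0.$$

By (7.1) with $\xi=\tau$ and Cauchy–Schwarz, $\partial_\tau\psi_\varepsilon\to0$ in $L^1(O)$. The integral curves of $\tau$ are the vertical translates of $\Gamma$. Integrating along them from the side $r=2$ gives $\psi_\varepsilon\to\mathbf 1_{\{z>g\}}$ in $L^1(O)$. Consequently
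$$re_\varepsilon\,dr\,dz\rightharpoonup Z\cdot D\mathbf 1_{\{z>g\}}=r\lambda\,\mathcal H^1\llcorner\Gamma.$$
That is, $\mu=\lambda(r)\mathcal H^2\llcorner S$.

Testing the first variation with normal fields shows that no nonzero weight on $S$ is stationary. ∎

## 8. Proof of Theorem F

Finiteness of $D_\varepsilon$ gives $u_j\in W^{2,2}_{\rm loc}\cap L^6_{\rm loc}$. By local mollification we may assume that $u_j$ is smooth. Theorem E(ii) applies, so it remains to prove that $Q=0$ and $\theta\in c_W\mathbb N$. Write $\xi_\varepsilon=\frac\varepsilon2|\nabla u|^2-W(u)/\varepsilon$.

**Step 1: an approximate Modica inequality.** *Let $\varepsilon=1$. For all $R,\tau>0$ there is $R'\ge R$ such that every $u\in C^2(B_{R'})$ satisfies*
$$\int_{B_R}\xi_+\le\tau+R'\int_{B_{R'}}f^2. \tag{8.1}$$

Test $f=\Delta u-u^3+u$ with $\chi^4u$, where $\chi$ is a cutoff. Young's inequality gives the universal bound
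$$\int_{B_1(x)}(|\nabla u|^2+u^4)\le C\Big(1+\int_{B_2(x)}f^2\Big). \tag{8.2}$$

Suppose that $u_i$ violates (8.1) with $R'=i\to\infty$. Then (8.2) forces $\int_{B_i}f_i^2\to0$. By (8.2) and (3.1), a subsequence converges strongly in $W^{1,2}_{\rm loc}$ to an entire weak solution $u$, whose $L^4$ norms on unit balls are uniformly bounded.

By Kato's inequality, $w=(|u|-1)_+$ satisfies $\Delta w\ge2w$. Its mollifications are bounded and satisfy the same inequality, so they vanish. Thus $|u|\le1$.

Modica's theorem [16] states that bounded entire scalar solutions satisfy $\xi\le0$. Since $\xi_+(u_i)\le\frac12|\nabla u_i|^2$, Vitali's theorem gives $\int_{B_R}\xi_+(u_i)\to0$. This is a contradiction.

**Step 2: the discrepancy vanishes.** Keep $\varepsilon=1$ and fix $\delta>0$. By (1.2), there are $R$ and $\tau>0$ such that $E(B_R)\le\tau$ implies
$$E(B_{R/2})\le\delta\big(E(B_R)+R^2D(B_R)\big).$$
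If instead $E(B_R)>\tau$, apply (8.1) with $\delta\tau$ in place of $\tau$. In both cases,
$$\int_{B_{R/2}(x)}\xi_+\le\delta\int_{B_R(x)}e+C_\delta\int_{B_{R'}(x)}f^2.$$

Integrate in $x$ and rescale. For $U\Subset U'\Subset\Omega$ and small $\varepsilon$, we get
$$\int_U(\xi_\varepsilon)_+\le2^n\delta E_\varepsilon(U')+C'_\delta\,\varepsilon^2D_\varepsilon(U').$$
So $(\xi_{\varepsilon_j})_+\to0$ in $L^1_{\rm loc}$. On the other hand, $\xi_{\varepsilon_j}\rightharpoonup\mu-2\zeta=(\operatorname{tr}Q)\mu\ge0$. Hence $Q=0$, $h=H$, and $\xi_{\varepsilon_j}\to0$ in $L^1_{\rm loc}$.

**Step 3: energy near the wells** (compare [12]). For $0<\delta<\frac12$, let $Y$ be the odd function with
$$Y(y)=-2\delta y\ \text{ on }[0,\tfrac12],\qquad Y(y)=\max(y-1,-\delta)\ \text{ for }y\ge\tfrac12.$$
Everywhere we have $YW'\ge0$, $Y'\ge-2\delta$ and $|Y|\le C\sqrt W$. For $|y|>1-\delta$ we have $Y'=1$ and $YW'\ge cW$. Testing $f_\varepsilon$ with $\varepsilon\psi^2Y(u)$ gives
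$$\int\psi^2\big(\varepsilon Y'(u)|\nabla u|^2+\varepsilon^{-1}Y(u)W'(u)\big)=O(\varepsilon).$$
Therefore
$$\limsup_j\int_{\{|u_j|>1-\delta\}}\psi^2e_{\varepsilon_j}\le C\delta\int\psi^2d\mu. \tag{8.3}$$

**Step 4: integrality.** Almost every point for $\mu$ has an approximate tangent plane, is a Lebesgue point of $\nu\otimes\nu$, and satisfies $\alpha(B_r)=O(r^{n-1})$. Fix such a point, and let $\theta$ be the density there.

Rescaling by $r$ multiplies $E$ by $r^{1-n}$ and $D$ by $r^{3-n}$. After a rotation, a diagonal argument gives a new sequence on $B^{n-1}_2\times(-2,2)$, with $\varepsilon_j\to0$ and bounded energy, such that
$$e_{\varepsilon_j}dx\rightharpoonup\theta\,\mathcal H^{n-1}\llcorner\{x_n=0\},\qquad\int\big(|\xi_{\varepsilon_j}|+\varepsilon_j|\nabla'u_j|^2+\varepsilon_jf_{\varepsilon_j}^2\big)\to0.$$
Here $x=(x',x_n)$, and $\nabla'$ is the gradient in $x'$. By (3.1), $\varepsilon_j^3|D^2u_j|^2$ is bounded in $L^1_{\rm loc}$. Estimate (8.3) also applies to this sequence.

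Take $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and put $p_j(x')=\int\chi(x_n)e_{\varepsilon_j}dx_n$. The first $n-1$ components of (1.1) give
$$\nabla'p_j=\operatorname{div}'X_j+g_j,$$
where
$$X_j=\int\chi\,\varepsilon_j\nabla'u_j\otimes\nabla'u_j\,dx_n,\qquad g_j=-\int\varepsilon_j(\chi'\partial_nu_j+\chi f_{\varepsilon_j})\nabla'u_j\,dx_n.$$
Both $X_j$ and $g_j$ tend to $0$ in $L^1$.

Allard's strong constancy lemma ([2]; see also [3, Lemma 2.1]) states that nonnegative $L^1$-bounded functions satisfying such an equation, with $X_j,g_j\to0$ in $L^1$, are precompact in $L^1_{\rm loc}$. Hence $p_j\to\theta$ in $L^1(B_1^{n-1})$.

Fix $\delta$. By Fubini's theorem and Chebyshev's inequality, we can choose $x_j'\in B_1^{n-1}$ so that the functions $w_j(t)=u_j(x_j',\varepsilon_jt)$, for $|t|\le1/\varepsilon_j$, have the following properties. Here $C$ is independent of $j$ and $\delta$.

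- The energy $\int(\frac12w_j'^2+W(w_j))$ tends to $\theta$, and its part in $|t|\ge1/(2\varepsilon_j)$ tends to $0$.
- $\int|\frac12w_j'^2-W(w_j)|\to0$ and $\int w_j''^2\le C$.
- The energy in $\{|w_j|>1-\delta\}$ is at most $C\delta$ for large $j$.

The functions $w_j$ and $w_j'$ are uniformly bounded and uniformly $\frac12$-Hölder. So $\frac12w_j'^2-W(w_j)\to0$ uniformly, and $|w_j|\to1$ at the endpoints.

For large $j$, therefore, $w_j'\ne0$ on $\{|w_j|\le1-\delta\}$. This set consists of finitely many intervals, say $N_j$, and on each of them $w_j$ crosses $[-1+\delta,1-\delta]$ monotonically. Since
$$0\le\tfrac12w'^2+W-|w'|\sqrt{2W}\le|\tfrac12w'^2-W|,$$
these intervals carry total energy $N_j\int_{-1+\delta}^{1-\delta}\sqrt{2W}+o(1)$. Hence $N_j\le C$ and $\operatorname{dist}(\theta,c_W\mathbb Z)\le C\delta$. Letting $\delta\to0$ proves integrality.

**Step 5: the Γ-limit.** We conclude as in [17]. The upper bound is due to Bellettini and Paolini [5].

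For the lower bound, let $u_j\to2\cdot\mathbf 1_U-1$ in $L^1$, with $E_{\varepsilon_j}+D_{\varepsilon_j}$ bounded. The Modica–Mortola inequality gives $\mu\ge c_W\mathcal H^{n-1}\llcorner\partial U$.

Schätzle's locality theorem [19] holds in every dimension. It states that if an integral varifold with $H\in L^2_{\rm loc}$ dominates the area measure of a $C^2$ hypersurface, then $H$ agrees a.e. on that hypersurface with the classical mean curvature. Therefore
$$\liminf_j\,(E_{\varepsilon_j}+D_{\varepsilon_j})(\Omega)\ge\int(1+|H|^2)\,d\mu\ge c_W\int_{\partial U}(1+|H_{\partial U}|^2)\,d\mathcal H^{n-1}.\qquad∎$$
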